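\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,times,amsmath,amssymb,framed}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\Box$\smallskip}
\newenvironment{proofof}[1]{\smallskip\noindent{\bf Proof of #1. }}{\hfill$\Box$\smallskip}
\newenvironment{reminder}[1]{\smallskip\noindent{\bf Reminder of #1 }\em}{\smallskip}

\def\E{{\sf E}}\def\NE{{\sf NE}}\def\coNE{{\sf coNE}}\def\NP{{\sf NP}}
\def\P{{\sf P}}\def\NEXP{{\sf NEXP}}\def\SIZE{{\sf SIZE}}\def\ACC{{\sf ACC}^0}
\def\eps{\varepsilon}\def\corr{\mathrm{corr}}\def\poly{\mathrm{poly}}
\DeclareMathOperator*{\Ex}{\mathbb{E}}

\title{Counting Versus Diagonalization:\\
Correlation Bounds and Natural Properties for Linear-Size Circuits}
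\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There are $2^{\Theta(n\log n)}$ Boolean circuits with $n$ inputs and $cn$ gates. By trying
all of them, one can construct a function uncorrelated with each, or certify that a random
function is hard. We show that neither task needs this search. For unrestricted circuits,
and all constants $c$ and $\eps>0$, we prove:

\smallskip
\noindent$\bullet$ In deterministic time $2^{n(\log n)^{1/2+o(1)}}$ one can construct, for
\emph{every} large $n$, a function whose correlation with each size-$cn$ circuit is at most
$2^{-(1/2-\eps)n}$. The constant $1/2$ is optimal.

\smallskip
\noindent$\bullet$ There is a property of truth tables, decidable in time $2^{o(n\log n)}$,
which holds for almost all functions and guarantees the same correlation bound.

\smallskip
\noindent As an application, $\NE\cap\coNE$ has no circuits of size $cn$; the hard language
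uses no advice and no oracle. The main idea is to replace the condition ``every circuit errs
on many inputs'' by a single signed sum that involves only $O(\log n)$ evaluations of a
circuit. The algorithms that recently refuted the Exponential Time Hypothesis apply to this
sum. Our property falls short of being decidable in polynomial time.
\end{abstract}

\section{Introduction}

A natural property, in the sense of Razborov and Rudich~\cite{RR}, is a test on truth tables
that is efficient (\emph{constructive}), accepts many functions (\emph{large}), and rejects
all functions with small circuits (\emph{useful}). Williams~\cite{Wnat} proved that $\NEXP$
lower bounds are equivalent to constructive useful tests, with largeness dropped. He also
asked whether the hard functions obtained from satisfiability algorithms can be made hard on
average, and he proved $\ACC$ lower bounds for $\NE\cap\coNE$ with one bit of advice.

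Satisfiability algorithms now reach unrestricted circuits. OpenAI~\cite{OpenAI} and
Anthropic~\cite{Claude} showed how to count the solutions of a size-$m$ circuit in time
$2^{O(m/\sqrt{\log m})}$. It follows that a language in $\E^{\NP}$ needs
$\Omega(n\sqrt{\log n})$ gates, in the worst case, for infinitely many
$n$~\cite[Corollary 1.4]{OpenAI}. That lower bound comes from the nondeterministic time
hierarchy, so it says nothing about how to recognize a \emph{typical} hard function. Can a
counting algorithm give a test that is large? Can it give hardness on average, at every input
length, without an oracle?

There is an immediate difficulty. The statement ``$f$ is hard'' has the form
$\forall C\,\exists x\,[C(x)\ne f(x)]$. To eliminate the inner quantifier by checking
examples, one needs $\Omega(n\log n)$ evaluations of $C$. The resulting instance has more
than $n^2$ gates, and the new algorithms are then much slower than trying every $C$. We get
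around this by using only $O(\log n)$ evaluations.

\paragraph{Optimal correlation bounds}
View Boolean functions as $\pm1$-valued, and let $\corr(f,g)=\Ex_x[f(x)g(x)]$.

\begin{theorem}\label{construct}
For every $\eps>0$ there is a deterministic algorithm that, given a sufficiently large $n$ and
$s\in[n,n\log n]$, runs in time
\[2^{O\left((s^2/n)\sqrt{\log n}\,(\log\log n)^{3/2}\right)}\]
and prints a $\poly(n)$-size circuit for a function $f$ on $n$ bits such that
$|\corr(f,C)|\le 2^{-(1/2-\eps)n}$ for all circuits $C$ of size at most $s$.
\end{theorem}

For $s=cn$ the running time is $2^{n(\log n)^{1/2+o(1)}}$. It is $2^{o(s\log s)}$ whenever
$s\le n(\log n)^{\gamma}$ for a constant $\gamma<1/2$. The constant $1/2$ in the correlation
bound cannot be increased: by Parseval's identity, every function has correlation at least
$2^{-n/2}$ in absolute value with some parity.

\paragraph{A large property, faster than exhaustive search}
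The same method gives a test for arbitrary truth tables, with a smaller saving.

\begin{theorem}\label{natural}
For all $c\ge1$ and $\eps>0$ there is a property $\mathcal P$ of Boolean functions such that,
for all sufficiently large $n$:
\begin{itemize}
\item (Constructivity) $\mathcal P$ is decidable from the truth table in deterministic time
$2^{n\log n/(\log\log n)^{1/2-o(1)}}$.
\item (Largeness) $\mathcal P$ holds for at least a $1-2^{-n}$ fraction of the functions on
$n$ bits.
\item (Usefulness) If $\mathcal P(f)$ holds, then $|\corr(f,C)|\le 2^{-(1/2-\eps)n}$ for all
circuits $C$ of size at most $cn$.
\end{itemize}
\end{theorem}

For a truth table of length $T$, the time is $T^{o(\log\log T)}$, while exhaustive search takes
$T^{\Theta(\log\log T)}$. In particular, no distribution over linear-size circuits is a
pseudorandom function with security $2^{\Omega(n\log n)}$, even if the whole wiring of the
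circuit is secret.

\paragraph{A lower bound without advice}
Theorem~\ref{construct} saves a factor of about $\sqrt{\log n}$ in the exponent $n\log n$. If
$\E$ has linear-size circuits, we can save this factor exactly, and then save it a second time
using nondeterminism. This leads to:

\begin{theorem}\label{necone}
For every constant $c$, $\NE\cap\coNE\not\subseteq\SIZE[cn]$.
\end{theorem}

\paragraph{The main idea}
Fix an even $k$, and sum over all $2^m$ circuits of the given size:
\[\Phi(f)=\sum_C\corr(f,C)^k=2^{-kn}\sum_C\ \sum_{x_1,\ldots,x_k}\ \prod_{i=1}^k f(x_i)C(x_i).\]
If $\Phi(f)$ is small, then $f$ is uncorrelated with every circuit. A random function has
correlation about $2^{-n/2}$ with a fixed circuit. So each evaluation of $C$ in this sum gains
a factor $2^{-n/2}$, where checking one example would gain a factor $1/2$. Hence
$k=O(m/n)=O(\log n)$ suffices. Universal circuits would still cost an extra factor of
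$\log n$. We avoid it by cutting $C$ into blocks and summing over the wiring inside each block
separately, so that only $O(kn)$ bits pass between blocks.

\paragraph{What is not proved}
The property in Theorem~\ref{natural} is not $\P$-natural, since its running time is
superpolynomial in the length of the truth table. The function in Theorem~\ref{construct} is
not shown to be in $\E$. The language in Theorem~\ref{necone} depends on $c$, and is only
shown to be hard in the worst case, infinitely often.

\section{Preliminaries}

Logarithms are in base two. Circuits use arbitrary gates of fan-in at most two, and their size
is the number of gates. An output bit $y$ is read as $(-1)^y$. The class $\SIZE[cn]$ consists
of the languages with circuits of size at most $cn$ for all large $n$. As usual, $\E$ and
$\NE$ are deterministic and nondeterministic time $2^{O(n)}$. Hidden constants may depend on
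$c$ and $\eps$.

\subsection{Counting and Networks}

We use one result without proof, and only for Theorem~\ref{necone}.

\begin{theorem}[{\cite[Theorem 1]{Claude}; see also \cite{OpenAI}}]\label{count}
The number of satisfying assignments of a 3-CNF formula $F$ with $m$ clauses can be computed
in deterministic time $2^{O(m/\sqrt{\log m})}\cdot\poly(|F|)$.
\end{theorem}

Introducing one variable per gate preserves the number of solutions. So the same bound holds
for circuits with at most $m$ gates and inputs.

\begin{definition}
A \emph{network} is a multigraph whose edges are called \emph{wires}. Each node has a
\emph{table}, which assigns an integer to each way of placing bits on the wires at that node.
The \emph{value} of the network is the sum, over all ways of placing bits on all wires, of the
product of the selected table entries.
\end{definition}

\subsection{Related Work}

\paragraph{Lower bounds for unrestricted circuits}
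For functions in $\P$, the bound $3.1n-o(n)$ of Li and Yang~\cite{LY} was recently raised to
$3.5n-o(n)$ by Mishra and Santhanam (see~\cite{CGGM}). Correlation bounds from gate elimination
apply to sizes below $3n$~\cite{CK,GKST}. Exhaustive diagonalization handles every size, and is
the basis of Kannan's theorem~\cite{Kannan}. The superlinear bound for $\E^{\NP}$
in~\cite{OpenAI} uses the method of Williams~\cite{Wimp,JMV}. Chen, Lyu and
Williams~\cite{CLW} extended that method to almost-everywhere and average-case bounds for
$\E^{\NP}$ against classes such as $\ACC$. Chukhin, Gajulapalli, Golovnev and
Mihajlin~\cite{CGGM} prove that either $\NE$ needs nearly maximum circuits or a constant-free
form of Valiant's conjecture holds. Our proofs use no time hierarchy theorem.

\paragraph{Testing truth tables}
Boneh, Ishai, Passel\`egue, Sahai and Wu~\cite{BIPSW} proposed exponentially secure
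pseudorandom functions of linear size as a natural proofs barrier to superlinear lower bounds.
When the wiring is public and the key has $O(n)$ bits, exhaustive search over keys already
takes time polynomial in the truth table. Theorem~\ref{natural} must also handle unknown
wiring. Ilango~\cite{Ilango} showed under the Exponential Time Hypothesis that minimizing
circuits for partial truth tables requires time $T^{\Omega(\log\log T)}$. Mazor and
Pass~\cite{MP} and Hirahara, Ilango and Williams~\cite{HIW} beat exhaustive search for
compression problems non-uniformly, by a constant factor in the exponent.

\paragraph{Sources of the techniques}
Applying conditional expectations to a moment of logarithmic order is a classical
derandomization technique~\cite{BR,MNN}. Our hard functions are instances of simple tabulation
hashing~\cite{PT}. One signed sum over inputs can reveal $\Omega(n)$ bits about a function, as
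in the algorithm of Bernstein and Vazirani~\cite{BV}. Sheshadri~\cite{Sheshadri} uses the new
counting algorithms to compute moments of a given array. The step we believe to be new is the
expression of a moment over \emph{all} small circuits by networks with few wires.

\section{Evaluating Networks}

We need a form of the new counting algorithms that allows integer tables and a few very large
nodes. The ideas in this section are not ours. The proof adapts the determinant argument behind
the subexponential counting algorithms~\cite{OpenAI,Claude}, following the account of Uezato and
Sonoda~\cite{US}. We give a short version that loses a logarithmic factor in the saving.

\begin{lemma}\label{contract}
Let $d\ge16$, $K=d^d$ and $N\ge K^3$. Suppose a network has at most $N$ wires and at most $N$
nodes, every node has degree at most $N/K$, and the tables are given explicitly, with entries
of at most $N^2$ bits. Then its value can be computed in deterministic time
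$2^{O(N\log d/\sqrt d)}$.
\end{lemma}

\begin{proof}
Since $d\le\log N$, factors of $N^{O(d)}$ are absorbed in the time bound. All numbers below are
rationals with $\poly(N)$ bits.

\emph{Step 1: make the wiring regular.}
Let $\Lambda=[d]^d$ be a set of $K$ labels. Give each node in turn the label whose nodes have
the least total degree so far. In the end every label has total degree at most $3N/K$.

Orient the wires arbitrarily. Subdivide each wire by a new node whose table tests its two bits
for equality; this preserves the value. For each ordered pair of labels, consider the wires
from the first label to the second, and spread their new nodes as evenly as possible over all
$K$ labels. Now the number of wires from any one label to any other (or to itself) is at most
$2(3N/K^2+K)\le8N/K^2$.

Let $B=\lfloor 8N/K^2\rfloor$. Merge all nodes with label $\alpha$ into one node, whose table
$T_\alpha$ is the product of their tables. Add dummy wires, which the tables force to carry $0$,
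until there are exactly $B$ wires from $\alpha$ to $\beta$ for all $\alpha,\beta\in\Lambda$.

Let $\Omega=\Lambda\times\Lambda\times[B]$ and $M=|\Omega|$, so $7N\le M\le8N$. We call
$(\alpha,\beta,i)$ a \emph{port} at node $\alpha$. The $i$th wire from $\alpha$ to $\beta$
leaves through port $(\alpha,\beta,i)$ and enters through port
$\pi(\alpha,\beta,i):=(\beta,\alpha,i)$. For $X,Y\subseteq\Omega$, let $T(X,Y)$ be the product
of the entries of all $T_\alpha$ when $1$'s leave through exactly the ports in $X$ and enter
through exactly the ports in $Y$. The value of the network is $Z=\sum_X T(X,\pi(X))$.

\emph{Step 2: deform the wiring.}
For $j\in[d]$, let $S_j$ be the permutation matrix on $\Omega$ that exchanges $\alpha_j$ with
$\beta_j$, and let $P_j=(\mathrm{Id}-S_j)/2$. The $P_j$ are commuting orthogonal projections.
For $0\le r\le M$, define
\[A(z_1,\ldots,z_d)=\prod_{j=1}^d(\mathrm{Id}+z_jP_j),\qquad
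Z_r(z_1,\ldots,z_d)=\sum_{|X|=|Y|=r}T(X,Y)\,\big(\det A[X,Y]\big)^2,\]
where $A[X,Y]$ is the submatrix with rows $X$ and columns $Y$. The polynomial $Z_r$ has degree
at most $2M$ in each variable, and does not depend on how $\Omega$ is ordered. The matrix
$A(-2,\ldots,-2)=\prod_jS_j$ is the permutation matrix of $\pi$. Therefore
$Z=\sum_rZ_r(-2,\ldots,-2)$.

\emph{Step 3: only low-order coefficients matter.}
Write $\mathbb R^\Omega=(\mathbb R^{d\times d})^{\otimes d}\otimes\mathbb R^B$. Then $S_j$
transposes the $j$th factor, and the $-1$ eigenspace of transposition has relative dimension
$p=(d-1)/(2d)$. So there is a fixed orthonormal basis in which $A(z,\ldots,z)$ is diagonal,
with entries $(1+z)^{e_1},\ldots,(1+z)^{e_M}$. A uniformly random $e_i$ has the binomial
distribution with parameters $d$ and $p$. Its variance is at most $d/4$, so
\[\sum_{i=1}^M|e_i-pd|\le M\sqrt d/2.\]
By the Cauchy--Binet formula, every $r\times r$ minor of $A(z,\ldots,z)$ is a linear combination
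of powers $(1+z)^e$ with $|e-rpd|\le M\sqrt d/2$. Consequently
\[Z_r(z,\ldots,z)=(1+z)^{\ell_r}Q_r(z),\qquad \ell_r=\max\{0,\lceil 2rpd-M\sqrt d\,\rceil\},\]
for a polynomial $Q_r$ of degree at most $\Delta=\lfloor2M\sqrt d\rfloor$. Since $1+z$ is
invertible modulo $z^{\Delta+1}$, we can recover $Q_r$ from $Z_r(z,\ldots,z)\bmod z^{\Delta+1}$,
and then evaluate at $z=-2$.

It is thus enough to find the coefficients in $Z_r$ of the monomials of total degree at most
$\Delta$. Each such monomial has degree at most $h=\lfloor2M/\sqrt d\rfloor$ in some variable
$z_j$. By interpolation, it suffices to compute $Z_r\bmod z_j^{h+1}$ for each $j$ and each of
the $N^{O(d)}$ settings of the other variables in $\{0,\ldots,2M\}$.

\emph{Step 4: these coefficients factor.}
Fix $j$ and such a setting, and write $A=A_0+z_jA_1$. Divide $\Omega$ into $d$ classes of size
$M/d$ according to $\alpha_j$, and order $\Omega$ class by class. The matrix $A_0$ is block
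diagonal, because $S_{j'}$ preserves $\alpha_j$ for $j'\ne j$. The formula for the determinant
of a sum gives
\[\det A[X,Y]=\sum_{\substack{I\subseteq X,\ J\subseteq Y\\|I|=|J|}}
z_j^{|I|}\,\chi_I(X)\,\chi_J(Y)\,\det A_1[I,J]\,\det A_0[X\setminus I,Y\setminus J],\]
where $\chi_I(X)=\prod_{x\in X}(-1)^{|\{i\in I\,:\,x\le i\}|}$. After squaring, $Z_r$ becomes a
sum over quadruples $(I,J,I',J')$. Modulo $z_j^{h+1}$, only sets of size at most $h$ contribute.
There are at most $(eM/h)^{4h}=2^{O(N\log d/\sqrt d)}$ such quadruples.

Fix one of them. Apart from a factor independent of $X$ and $Y$, the summand is a product of $d$
terms, each depending only on the restrictions of $X$ and $Y$ to one class. This is clear for
$T(X,Y)$, for the signs, and for the conditions $I\cup I'\subseteq X$ and $J\cup J'\subseteq Y$.
A minor of $A_0$ is the product of the corresponding minors of its blocks, if we declare a
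non-square minor to be zero. This convention also enforces $|X|=|Y|$. To keep track of $r$,
multiply the summand by $y^{|X|}$ for a formal variable $y$. The sum over all $X$ and $Y$ is now
a product of $d$ sums with $4^{M/d}$ terms each. Computing them directly, for each quadruple,
takes time $2^{O(N\log d/\sqrt d)}$ in total.
\end{proof}

\section{Moments, Hard Functions, and Natural Properties}

Throughout this section $n$ is large and $n\le s\le n\log n$.

\subsection{Summing Over All Circuits}

Let $v=\lceil s^{2/3}\rceil$ and $q=\lceil5s/v\rceil$. We describe a circuit as a sequence of
$q$ blocks. Block $1$ owns the first $v$ input variables, block $2$ owns the next $v$, and so on
until the variables run out.

\begin{definition}
A \emph{layout} is an array $w=(w_{ab})_{1\le a<b\le q}$ of nonnegative integers whose row and
column sums are at most $2v$. Given $w$, a \emph{part} for block $a$ is a circuit with exactly
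$v$ gates. Its inputs are the constant $0$, the variables owned by block $a$, and
$\sum_{b<a}w_{ba}$ incoming bits. It has a list of $\sum_{b>a}w_{ab}$ outgoing bits, each of
which is an input or a gate. A part for block $q$ also designates a result bit.

A \emph{segmented circuit} is a layout together with one part for each block. To evaluate it,
run the parts in order. Block $a$ sends its first $w_{a,a+1}$ outgoing bits to block $a+1$, its
next $w_{a,a+2}$ outgoing bits to block $a+2$, and so on. The output is the result bit.
\end{definition}

Let $\mathcal S$ be the set of segmented circuits. Different members may compute the same
function.

\begin{lemma}\label{segment}
Every function with a circuit of size at most $s$ is computed by a member of $\mathcal S$. There
are $2^{o(n)}$ layouts, and $|\mathcal S|\le2^m$, where $m=a_0s\lceil\log s\rceil$ for an
absolute integer constant $a_0$.
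\end{lemma}

\begin{proof}
We may assume that the output of the circuit feeds no gate. By adding at most $2s$ identity
gates, we make every fan-out at most two. Counting the variables, there are now at most $4s$
vertices. Append a chain of identity gates to the output, so that there are exactly $qv$
vertices. List them in topological order, with the variables first and the output last, and cut
the list into $q$ groups of $v$ vertices. At most $2v$ edges enter each group, and at most $2v$
leave it. Let $w_{ab}$ be the number of edges from group $a$ to group $b$. After padding with
unused gates, each group is a part for this layout.

There are at most $(2v+1)^{q^2}=2^{O(s^{2/3}\log s)}$ layouts. Given the layout, a part is
specified by $O(v\log v)$ bits. Finally, $qv=O(s)$.
\end{proof}

From now on, set
\[k=2\Big\lceil\frac{m}{\eps n}\Big\rceil,\qquad N=13ks,\qquad
\Phi(f)=\sum_{C\in\mathcal S}\corr(f,C)^k.\]
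Note that $k=\Theta((s/n)\log n)$ and $m/k\le\eps n/2$. Since $k$ is even, every term of
$\Phi(f)$ is nonnegative. By Lemma~\ref{segment},
\begin{equation}\label{certificate}
|\corr(f,C)|\le\Phi(f)^{1/k}\quad\text{for all circuits $C$ of size at most $s$.}
\end{equation}

In the next lemma, a \emph{free wire} is a wire with only one end attached.

\begin{lemma}\label{network}
For each layout $w$, one can construct in time $2^{o(n)}$ a network $\mathcal N_w$ with $q$
nodes, degrees at most $5vk$, and at most $N$ wires, of which $kn$ are free. If the free wires
are fixed to carry $x_1,\ldots,x_k\in\{0,1\}^n$, then the value of $\mathcal N_w$ is
\[\sum_{C\in\mathcal S\text{ with layout }w}\ \prod_{i=1}^kC(x_i).\]
\end{lemma}

\begin{proof}
There is one node for each block. Nodes $a<b$ are joined by $kw_{ab}$ wires, and node $a$ has
$k$ free wires for each variable it owns. An assignment to the wires at node $a$ therefore lists
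$k$ claimed input-output pairs for block $a$. For $a<q$, the table entry is the number of parts
consistent with all $k$ pairs. For $a=q$, each consistent part is counted with the sign
$(-1)^{y_1+\cdots+y_k}$, where $y_i$ is its result bit on the $i$th input.

Expand each table entry as a sum over parts. A choice of one part per block is a segmented
circuit $C$ with layout $w$. Once $C$ and $x_1,\ldots,x_k$ are fixed, exactly one assignment to
the remaining wires is consistent, by induction on the blocks. It contributes $\prod_iC(x_i)$.

Each degree is at most $k(v+2v+2v)$, and there are at most $k(2vq+n)\le13ks$ wires. Enumerating
all assignments and all parts at a node takes time $2^{O(vk+v\log v)}=2^{o(n)}$. Each entry has
$O(v\log v)$ bits.
\end{proof}

We also need an elementary bound. Call a sequence \emph{even} if each value occurs in it an even
number of times. The positions of an even sequence of length $k$ can be split into pairs with
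equal values, and there are at most $k^{k/2}$ pairings. Hence for independent uniform strings
$y_1,\ldots,y_k\in\{0,1\}^{\ell}$,
\begin{equation}\label{even}
\Pr[(y_1,\ldots,y_k)\text{ is even}]\le(k2^{-\ell})^{k/2}.
\end{equation}

\subsection{Constructing a Hard Function}

\begin{reminder}{Theorem~\ref{construct}}
In deterministic time $2^{O((s^2/n)\sqrt{\log n}(\log\log n)^{3/2})}$ one can print a
$\poly(n)$-size circuit for a function whose correlation with every circuit of size at most $s$
is at most $2^{-(1/2-\eps)n}$ in absolute value.
\end{reminder}

The saving in Lemma~\ref{contract} is largest when all nodes are small. So we look for $f$
among products of functions that each read only a few variables.

\begin{proofof}{Theorem~\ref{construct}}
Let $b=\lceil\log n\rceil$ and $t=\lceil n/b\rceil$. Cut an input $x$ into pieces
$x^{(1)},\ldots,x^{(t)}$ of at most $b$ bits, and view each piece as an element of
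$\mathbb F_{2^b}$, padding with zeroes if necessary. A \emph{seed} $\sigma$ is a list of $t$
polynomials $p_1,\ldots,p_t$ over $\mathbb F_{2^b}$, each of degree less than $k$. It has $tkb$
bits. Define
\[g_j(y)=(-1)^{\text{first bit of }p_j(y)},\qquad f_\sigma(x)=\prod_{j=1}^tg_j(x^{(j)}).\]
From $\sigma$ we can easily print a $\poly(n)$-size circuit for $f_\sigma$.

For a random seed, the $g_j$ are independent, and each has $k$-wise independent uniform values.
So for fixed $x_1,\ldots,x_k$, the expectation of $\prod_if_\sigma(x_i)$ is $1$ if
$(x_1^{(j)},\ldots,x_k^{(j)})$ is even for every $j$, and is $0$ otherwise. Applying
\eqref{even} to each piece, we get for every $C$ that
\[\Ex_\sigma\big[\corr(f_\sigma,C)^k\big]
=\Ex_{x_1,\ldots,x_k}\Big[\prod_iC(x_i)\cdot\Ex_\sigma\prod_if_\sigma(x_i)\Big]
\le(k^t2^{-n})^{k/2}.\]
Thus the average of $\Phi(f_\sigma)$ is at most $2^m(k^t2^{-n})^{k/2}$. Suppose
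$\Phi(f_\sigma)$ is at most its average. Then by \eqref{certificate}, every circuit $C$ of size
at most $s$ satisfies
\[|\corr(f_\sigma,C)|\le2^{m/k}\,k^{t/2}\,2^{-n/2}\le2^{-(1/2-\eps)n},\]
because $m/k\le\eps n/2$ and $t\log k=O(n\log\log n/\log n)$.

It remains to find such a seed. For a bit string $\rho$, let $\Psi(\rho)$ be the sum of
$2^{kn}\Phi(f_\sigma)$ over all seeds $\sigma$ that begin with $\rho$.

\begin{framed}
\noindent Start with $\rho$ empty.\\
While $|\rho|<tkb$: compute $\Psi(\rho0)$ and $\Psi(\rho1)$, and append the bit giving the
smaller value.\\
Output $\sigma=\rho$.
\end{framed}

The average of $\Phi$ over the extensions of $\rho$ never increases, so the output is a suitable
seed.

To compute $\Psi(\rho)$, add $t$ nodes to $\mathcal N_w$. The $j$th new node is attached to the
free wires carrying $x_1^{(j)},\ldots,x_k^{(j)}$. Its table entry is the sum of
$\prod_ig_j(x_i^{(j)})$ over all $p_j$ consistent with $\rho$. This table is computable in time
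$2^{O(kb)}=2^{o(n)}$. The polynomials use disjoint bits of the seed, so the product of the $t$
new entries is the sum of $\prod_if_\sigma(x_i)$ over the extensions $\sigma$ of $\rho$. By
Lemma~\ref{network}, $\Psi(\rho)$ is the sum, over all layouts $w$, of the values of these
networks.

All degrees are at most $5vk\le N/s^{1/4}$. So Lemma~\ref{contract} applies with the largest $d$
such that $d^d\le s^{1/4}$, and this $d$ is $\Theta(\log n/\log\log n)$. Since
$N=O((s^2/n)\log n)$, one network is evaluated within the time bound of the theorem. Only
$2^{o(n)}$ networks are evaluated in all.
\end{proofof}

\subsection{The Natural Property}

\begin{reminder}{Theorem~\ref{natural}}
There is a property, decidable in time $2^{n\log n/(\log\log n)^{1/2-o(1)}}$, that holds for a
$1-2^{-n}$ fraction of functions and implies correlation at most $2^{-(1/2-\eps)n}$ in absolute
value with every circuit of size at most $cn$.
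\end{reminder}

\begin{proof}
Take $s=\lceil cn\rceil$, so that $k=\Theta(\log n)$ and $N=\Theta(n\log n)$. Let
$\mathcal P(f)$ be true if and only if
\[\Phi(f)\le2^{m+n}(k2^{-n})^{k/2}.\]

\emph{Largeness.} For a uniformly random $f$, the expectation of $\prod_if(x_i)$ is $1$ if
$(x_1,\ldots,x_k)$ is even, and $0$ otherwise. By \eqref{even},
$\Ex_f\Phi(f)\le2^m(k2^{-n})^{k/2}$. Markov's inequality shows that $\mathcal P$ fails with
probability at most $2^{-n}$.

\emph{Usefulness.} If $\mathcal P(f)$ holds, then \eqref{certificate} bounds every correlation by
$2^{(m+n)/k}\sqrt k\,2^{-n/2}$. This is at most $2^{-(1/2-\eps)n}$ for large $n$.

\emph{Constructivity.} Add $k$ nodes to $\mathcal N_w$. The $i$th is attached to the $n$ free
wires carrying $x_i$, and its table is the truth table of $f$. By Lemma~\ref{network}, the values
of these networks sum to $2^{kn}\Phi(f)$. All degrees are at most $\max\{n,5vk\}\le N/k$. So
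Lemma~\ref{contract} applies with the largest $d$ such that $d^d\le k$. This $d$ is
$(\log\log n)^{1-o(1)}$, which gives the stated running time.
\end{proof}

\section{A Lower Bound for \texorpdfstring{$\NE\cap\coNE$}{NE and coNE}}

In this section we cannot afford the $\log\log n$ factors in Theorem~\ref{construct}. If $\E$ has
linear-size circuits, then the nodes of our networks can be replaced by small circuits, and
Theorem~\ref{count} removes those factors.

\begin{lemma}\label{faster}
Let $c\ge1$ be an integer, and suppose $\E\subseteq\SIZE[cn]$. Then the seed produced in the
proof of Theorem~\ref{construct}, for $s=cn$ and $\eps=1/4$, can be computed in deterministic
time $2^{O(n\sqrt{\log n})}$.
\end{lemma}

\begin{proof}
Here $k=O(\log n)$. It suffices to evaluate one of the networks in that proof within the stated
time. Every table entry in it has the form $\sum_gR(u,y,g)$ with $R\in\{-1,0,1\}$. The string $y$
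lists the bits on the wires at the node. For a block node, $g$ ranges over encodings of parts
under a fixed injective encoding, and $R=0$ on invalid encodings. For a piece node, $g$ ranges
over the unfixed bits of the polynomial $p_j$. The string $u$ holds the parameters of the node,
together with any fixed bits of $p_j$.

One algorithm computes $R$ for all nodes, in time $2^{O(|u|+|y|+|g|)}$. Hence the language
\[L_R=\{(u,y,g,e): e\in\{0,1\}\text{ and }R(u,y,g)=(-1)^e\}\]
is in $\E$, and has circuits of linear size. We need it at input length $O(v\log n)$ for each of
the $q$ block nodes, and at length $O(kb)$ for each of the $t$ piece nodes. These lengths sum to
$O(n\log n)$. Each is $O(n^{2/3}\log n)$, so minimum circuits at these lengths can be found by
exhaustive search in time $2^{o(n)}$.

Take one such circuit per node, with $u$ hard-coded and with its own variables $g$ and $e$. The
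two ends of each wire share a variable. The value of the network is the number of assignments
that satisfy all these circuits and set an even number of the $e$'s to $1$, minus the number that
satisfy them and set an odd number to $1$. Both numbers count the solutions of a circuit with
$O(n\log n)$ gates and inputs. By Theorem~\ref{count}, they are computable in time
$2^{O(n\sqrt{\log n})}$.
\end{proof}

The second saving comes from guessing a small circuit for a computation tableau and checking it
with a satisfiability algorithm, as in~\cite{KL,Wimp}.

\begin{reminder}{Theorem~\ref{necone}}
For every constant $c$, $\NE\cap\coNE\not\subseteq\SIZE[cn]$.
\end{reminder}

\begin{proof}
Suppose $\NE\cap\coNE\subseteq\SIZE[cn]$, where without loss of generality $c$ is a positive
integer. Then $\E\subseteq\SIZE[cn]$. By Lemma~\ref{faster}, there is a one-tape Turing machine
that maps $1^n$ to a seed $\sigma_n$ in fewer than $2^{\tau}-1$ steps, where
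$\tau=a_1n\lceil\sqrt{\log n}\,\rceil$ for a constant $a_1$. For large $n$, the function
$f_{\sigma_n}$ has no circuit of size $cn$. We may assume that the tape is one-way infinite, that
the output is left at its beginning, and that the final configuration repeats forever.

Consider the $2^\tau\times2^\tau$ tableau of this computation. Its cell $(i,j)$ records, in
$O(1)$ bits, the contents of tape square $j$ at time $i$, along with the state if the head is
there. Given $1^n$ and the $\tau$-bit strings $i$ and $j$, any chosen bit of the cell is
computable in time $2^{O(\tau)}$. These bits therefore form a language in $\E$. By assumption,
some circuit of size at most $a_2\tau$ maps $(i,j)$ to cell $(i,j)$, where $a_2$ is a constant.

For any proposed circuit $D$ of this size, let $D'(i,j)$ output $1$ if either
\begin{itemize}
\item $i=0$ and $D(0,j)$ disagrees with the initial configuration, or
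\item $i>0$ and $D(i,j)$ does not follow from $D(i-1,j-1)$, $D(i-1,j)$ and $D(i-1,j+1)$ by the
transition rule. Cells outside the tableau are treated as fixed boundary symbols.
\end{itemize}
The circuit $D'$ uses four copies of $D$ and $O(1)$ comparisons, increments and decrements of
$\tau$-bit numbers, so it has size $O(\tau)$. By induction on $i$, it is unsatisfiable exactly
when $D$ computes the tableau. Now run the following nondeterministic procedure.

\begin{framed}
\noindent On input $x\in\{0,1\}^n$, guess a circuit $D$ of size at most $a_2\tau$.\\
Count the solutions of $D'$ using Theorem~\ref{count}, and \emph{fail} if there are any.\\
Read $\sigma_n$ from the last row of the tableau, using $D$. Output $f_{\sigma_n}(x)$.
\end{framed}

The running time is $2^{O(\tau/\sqrt{\log\tau})}=2^{O(n)}$. For every large $n$, some guess does
not fail, and all guesses that do not fail output $f_{\sigma_n}(x)$. Define the language
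$\{x:f_{\sigma_{|x|}}(x)=-1\}$, taking it to be empty at small lengths. It is in
$\NE\cap\coNE$, and it has no circuits of size $cn$ at any large length. This is a contradiction.
\end{proof}

\section{Conclusion}

Counting algorithms can be used to diagonalize directly against all small circuits. Used in this
way, they give properties that are large, and hardness that holds on average at every large input
length. Three questions remain.

\smallskip
$\bullet$ \emph{Is there a $\P$-natural property useful against linear size?} The saving in
Theorem~\ref{natural} is small because the truth table of $f$ enters through $\Theta(\log n)$
large nodes. A polynomial-time test would need a much better way to handle them.

\smallskip
$\bullet$ \emph{Can the function in Theorem~\ref{construct} be placed in $\E$ for $s=cn$?} By our
proof, it would suffice to evaluate networks with $N$ wires and degrees at most $N^{3/4}$ in time
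$2^{O(N/\log N)}$.

\smallskip
$\bullet$ \emph{Can the method handle larger circuits?} Each evaluation costs $\Theta(s)$ wires
and gains only $n/2$ bits, which explains the factor $s^2/n$ in Theorem~\ref{construct}. We do
not know how to improve this ratio.

\begin{thebibliography}{99}\small
\bibitem{BR} B. Berger and J. Rompel. Simulating $(\log^c n)$-wise independence in NC.
\emph{J. ACM}, 1991.
\bibitem{BV} E. Bernstein and U. Vazirani. Quantum complexity theory.
\emph{SIAM J. Comput.}, 1997.
\bibitem{BIPSW} D. Boneh, Y. Ishai, A. Passel\`egue, A. Sahai and D. Wu. Exploring crypto dark
matter. \emph{TCC}, 2018.
\bibitem{CLW} L. Chen, X. Lyu and R. Williams. Almost-everywhere circuit lower bounds from
non-trivial derandomization. \emph{FOCS}, 2020.
\bibitem{CK} R. Chen and V. Kabanets. Correlation bounds and \#SAT algorithms for small
linear-size circuits. \emph{COCOON}, 2015.
\bibitem{CGGM} N. Chukhin, K. Gajulapalli, A. Golovnev and I. Mihajlin. A little derandomization
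goes a long way: unconditional circuit lower bounds using low-degree PIT. arXiv:2611.07972, 2026.
\bibitem{Claude} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.
\bibitem{GKST} A. Golovnev, A. Kulikov, A. Smal and S. Tamaki. Gate elimination: circuit size
lower bounds and \#SAT upper bounds. \emph{Theoret. Comput. Sci.}, 2018.
\bibitem{HIW} S. Hirahara, R. Ilango and R. Williams. Beating brute force for compression
problems. \emph{STOC}, 2024.
\bibitem{Ilango} R. Ilango. Constant depth formula and partial function versions of MCSP are
hard. \emph{FOCS}, 2020.
\bibitem{JMV} H. Jahanjou, E. Miles and E. Viola. Local reductions. \emph{ICALP}, 2015.
\bibitem{Kannan} R. Kannan. Circuit-size lower bounds and non-reducibility to sparse sets.
\emph{Information and Control}, 1982.
\bibitem{KL} R. Karp and R. Lipton. Some connections between nonuniform and uniform complexity
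classes. \emph{STOC}, 1980.
\bibitem{LY} J. Li and T. Yang. $3.1n-o(n)$ circuit lower bounds for explicit functions.
\emph{STOC}, 2022.
\bibitem{MP} N. Mazor and R. Pass. The non-uniform perebor conjecture for time-bounded Kolmogorov
complexity is false. \emph{ITCS}, 2024.
\bibitem{MNN} R. Motwani, J. Naor and M. Naor. The probabilistic method yields deterministic
parallel algorithms. \emph{J. Comput. Syst. Sci.}, 1994.
\bibitem{OpenAI} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
\bibitem{PT} M. P\u{a}tra\c{s}cu and M. Thorup. The power of simple tabulation hashing.
\emph{J. ACM}, 2012.
\bibitem{RR} A. Razborov and S. Rudich. Natural proofs. \emph{J. Comput. Syst. Sci.}, 1997.
\bibitem{Sheshadri} K. Sheshadri. Coefficient-space computation and arithmetic tensor complexity.
arXiv:2612.00999, 2026.
\bibitem{US} Y. Uezato and S. Sonoda. Uniform subexponential ${\sf TC}^0$-Frege refutations of
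CNFs. arXiv:2612.06123, 2026.
\bibitem{Wimp} R. Williams. Improving exhaustive search implies superpolynomial lower bounds.
\emph{STOC}, 2010.
\bibitem{Wnat} R. Williams. Natural proofs versus derandomization. \emph{SIAM J. Comput.}, 2016.
Preliminary version in \emph{STOC}, 2013.
\end{thebibliography}

\end{document}
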